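# First-order phase transitions for inference of matrix tensor products in finite dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We place the inference problem of finite-rank matrix tensor products on $\mathbb Z^d$, with $N$ rows of the signal at each site and observations that involve only neighboring sites. In the mean-field problem, the minimal mean-square error jumps at the shocks of a Hamilton–Jacobi equation. We show that for $d\ge3$ the jump is present for every sufficiently large fixed $N$, and that its location and size converge to the mean-field values. For $d\le2$, the error is continuous for every $N$. The first result covers every transition between two phases in rank-one models of any order, and in finite-rank models with a convex, nondegenerate nonlinearity. No symmetry between the phases is assumed. As a special case, we obtain a finite-range Ising $p$-spin glass on $\mathbb Z^3$ with a first-order transition on the Nishimori line.

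## 1. Introduction

In many high-dimensional inference problems, the best achievable error drops discontinuously at a critical signal-to-noise ratio. A general model for this is the observation of

$$Y=\sqrt{\frac{2t}{N^{p-1}}}\,X^{\otimes p}A+W,\tag{1.1}$$

where $X\in\mathbb R^{N\times K}$ has i.i.d. rows, $A\in\mathbb R^{K^p\times L}$ is deterministic, and $W$ is standard Gaussian. As $N\to\infty$, the free energy converges to the solution of $\partial_tf-\mathsf H(\nabla f)=0$, and the minimal mean-square error (MMSE) jumps where this solution has a shock. In (1.1), every row interacts with every other row. We ask whether the jump survives when the interactions have finite range.

Let $B=\{0,1\}^d$, and put an independent signal $X_z\in\mathbb R^{N\times K}$ at each $z\in\mathbb Z^d$. Let $X_{[v]}\in\mathbb R^{2^dN\times K}$ be obtained by stacking the matrices $2^{-d/2}X_z$ for $z\in v+B$. We observe

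$$Y_v=\sqrt{\frac{2t}{N^{p-1}}}\,X_{[v]}^{\otimes p}A+W_v,\qquad v\in\mathbb Z^d.\tag{1.2}$$

Here $N$ is fixed and the lattice is infinite, so each row interacts with a bounded number of others. If $N=R^d$, this is a periodic model with one row per site and range of order $R$.

The mean-field problem is well understood. Spiked matrices and tensors were treated in [3, 4, 17, 20, 21], among other works. Following the approach of Mourrat [23], Chen and Xia [7] identified the limit for (1.1) when $\mathsf H$ is convex, and Chen, Mourrat and Xia [6] removed this assumption. Spatially coupled models similar to (1.2) serve as a tool in [3], with $N\to\infty$ taken first. At fixed range, ordered phases are known to exist in synchronization problems [1, 14], and local algorithms are known to be asymptotically optimal under side information [11]. These results do not determine the order of a transition.

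The same question arises in the theory of glasses. For systems without disorder, Lebowitz, Mazel and Presutti [19] showed how a mean-field first-order transition can persist at large finite range. Franz and Toninelli [13] proved that the free energy of Kac spin glasses converges to its mean-field value, and proposed this as a first step toward an analogous theory. Krzakala and Zdeborová [18] argued that a finite-dimensional spin glass with a first-order transition on the Nishimori line would realize the ideal glass transition. To our knowledge, no such transition has been established for a Kac spin glass.

The argument of Imry and Ma [16] suggests that the answer depends on the dimension. Disorder rounds first-order transitions for $d\le2$, as proved by Aizenman and Wehr [2], while the random field Ising model remains ordered for $d\ge3$ [5]. Ding and Zhuang [9] gave a short proof of the latter fact, using the coarse-graining of Fisher, Fröhlich and Spencer [12]. Their argument and its extension in [8] require weak disorder and a symmetry that exchanges the phases. In (1.2), the disorder is the whole interaction. The two phases are not related by any symmetry, and no decay of correlations is available inside either of them.

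We prove that the jump persists for $d\ge3$ (Theorem 2.1) and disappears for $d\le2$ (Theorem 2.2). The second result is an adaptation of [2]. The first is a Peierls argument carried out on free energies, and it has three ingredients.

1. The interactions along a contour can be replaced by linear channels, and restored, with an error proportional to the size of the contour. This is a local and quenched form of the interpolation bounds of [10, 15, 17].
2. In a pure phase, the mean free energy of an arbitrary region is proportional to its volume, up to a *small* multiple of its boundary. We prove this by moving along a characteristic of the Hamilton–Jacobi equation until the system becomes a product measure.
3. The spin flip of [9] is replaced by a resampling of the disorder on one side of the contour.

Section 2 contains the setting, the results and the application to spin glasses. Section 3 collects basic estimates. The first two ingredients are established in Sections 4 and 5, and contours are constructed in Section 6. The two theorems are proved in Sections 7 and 8. The infinite-volume limit is treated in Appendix A.

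## 2. Setting and main results

### 2.1. Setting

Fix $K,L,d\in\mathbb N$, an integer $p\ge2$, and a compactly supported probability measure $P$ on $\mathbb R^K$. The rows of all the $X_z$ are independent with law $P$. The dot denotes the entrywise inner product. We write $\mathbf S^K_+$ for the cone of positive semidefinite matrices, with its usual order. Distances and connectivity on lattices refer to the sup-norm.

For configurations $x=(x_z)$ and $x'=(x'_z)$, and for $r\in\mathbb R^{K\times K}$, set

$$\tilde x_v=x_{[v]}^{\otimes p}A,\qquad R_v(x,x')=\frac1Nx_{[v]}^\intercal x'_{[v]},\qquad \mathsf H(r)=(AA^\intercal)\cdot r^{\otimes p}.$$

Then $\tilde x_v\cdot\tilde x'_v=N^p\,\mathsf H(R_v(x,x'))$. Besides (1.2), we allow side information $\overline Y_z=X_z\sqrt{2h}+Z_z$, where $h\in\mathbf S^K_+$ may be zero and $Z$ is standard Gaussian. Define

$$e_N(t)=\frac1{N^p}\mathbb E\big|\mathbb E[\tilde X_0\mid Y,\overline Y]\big|^2,\qquad e^{\rm w}_{N,m}(t)=\frac1{N^p}\mathbb E\big|\mathbb E[\tilde X_0\mid Y,\overline Y,(X_z)_{|z|>m}]\big|^2,$$

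and let $e_N^{\rm w}=\lim_{m\to\infty}e^{\rm w}_{N,m}$. The normalized MMSE for $\tilde X_0$ is $N^{-p}\mathbb E|\tilde X_0|^2-e_N(t)$. By Lemma A.1, $e_N$ is nondecreasing and left-continuous, and $e_N^{\rm w}(t)=e_N(t+)$.

Let $\psi$ be the free energy of a single row observed through the side channel:

$$\psi(h)=\mathbb E\log\int\exp\big(\sqrt{2h}\cdot(x^\intercal\overline Y)-h\cdot(x^\intercal x)\big)P(\mathrm dx).$$

Set $\psi^*(q)=\sup_{k\in\mathbf S^K_+}\{k\cdot q-\psi(k)\}$. For $\theta=(t,h)$, the mean-field free energy is given by the Hopf formula [6, 7]

$$f(\theta)=\max_{q\in\mathbf S^K_+}\Phi_\theta(q),\qquad\Phi_\theta(q)=h\cdot q+t\mathsf H(q)-\psi^*(q).\tag{2.1}$$

The function $\Phi_\theta$ is upper semicontinuous and equals $-\infty$ outside a fixed bounded set.

### 2.2. Main results

We call $\theta_c=(t_c,h_c)$, with $t_c>0$, a *simple transition* if $\Phi_{\theta_c}$ has exactly two maximizers $q^-$ and $q^+$, and

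$$e^-:=\mathsf H(q^-)<e^+:=\mathsf H(q^+).$$

In this case, $e^-$ and $e^+$ are the left and right derivatives of $f(\cdot,h_c)$ at $t_c$. We will use the following condition.

**(C)** We have $\mathsf H>0$ on $\mathbf S^K_+\setminus\{0\}$, and either $K=1$ or $\mathsf H$ is convex on $\mathbb R^{K\times K}$.

**Theorem 2.1.** *Let $d\ge3$. Assume (C), let $(t_c,h_c)$ be a simple transition, and take $h=h_c$. Then there is a sequence $t_N\to t_c$ such that*

$$\lim_{N\to\infty}e_N(t_N)=e^-,\qquad\lim_{N\to\infty}e_N(t_N+)=e^+.$$

*In particular, for every sufficiently large $N$, the MMSE is discontinuous at $t_N$.*

**Theorem 2.2.** *Let $d\le2$. For every $A$, $h$ and $N$, the function $e_N$ is continuous and equal to $e_N^{\rm w}$.*

**Remark 2.3** (On the assumptions). For $K=1$, condition (C) only says that $A\neq0$. In this case, all but countably many of the points $(t,h)$ with $t>0$ at which $\partial_tf$ jumps are simple transitions. Indeed, (2.1) defines a convex function on $\mathbb R^2$. Three maximizers give three noncollinear subgradients $(\mathsf H(q),q)$, and subdifferentials at distinct points have disjoint interiors. We do not treat three or more coexisting phases, nor nonconvex $\mathsf H$ with $K\ge2$.

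**Remark 2.4** (Information from infinity). Since $e_N^{\rm w}(t_N)=e_N(t_N+)$, at $t=t_N$ revealing the signal arbitrarily far from the origin lowers the error at the origin by a fixed amount. Consider the point-to-set length

$$\min\{m:e^{\rm w}_{N,m}(t)\le(e^-+e^+)/2\}.$$

For large $N$, it is finite when $t<t_N$. It diverges as $t\uparrow t_N$, because each $e^{\rm w}_{N,m}$ is continuous.

### 2.3. Special case

Let $K=L=1$, $A=1$, $h=0$, $p\ge3$, and let $P$ be uniform on $\{-1,1\}$. In the variables $\sigma_i=x_iX_i$, the posterior is the Ising spin glass with weight

$$\exp\Big(\sum_v\ \sum_{i_1,\dots,i_p\in(v+B)\times\{1,\dots,N\}}J_{v,i_1,\dots,i_p}\,\sigma_{i_1}\cdots\sigma_{i_p}\Big).\tag{2.2}$$

The couplings are i.i.d. Gaussian, with mean and variance both equal to $2t\,2^{-dp}N^{1-p}$. This is the Nishimori line. Moreover, $e_N(t)$ is the averaged $p$-th moment of the magnetization in $B$, in the infinite-volume limit with free boundary conditions.

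**Corollary 2.5.** *For $d\ge3$, $p\ge3$ and all large $N$, the quenched pressure of (2.2) is not differentiable in $t$ at some $t_N>0$. There is $q^+>0$ such that $e_N(t_N)\to0$ and $e_N(t_N+)\to(q^+)^p$.*

*Proof.* By Lemma A.1, the pressure per spin is $\log2+t+\int_0^te_N$. It therefore suffices to find a simple transition with $q^-=0$.

By Lemma 3.2, the maximizers of $\Phi_{(t,0)}$ are those of $\Psi_t(q)=\psi(ptq^{p-1})-(p-1)tq^p$, and they lie in $[0,1]$. Since $k-\log2\le\psi(k)\le Ck^2$, the number $t_c=\sup\{t:f(t,0)=0\}$ is positive and finite. The same bound gives $q_0>0$ such that $\Psi_t<0$ on $(0,q_0]$ for $t$ near $t_c$. Letting $t\downarrow t_c$, we see that $\Psi_{t_c}$ is maximized at $0$ and at some $q^+\ge q_0$.

Zhou [25, Theorem 5] proved that $\Psi_t$, which is his $C_\beta$ with $\beta^2=2t$, has at most two critical points in $(0,\infty)$. A second positive maximizer would produce three. ∎

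## 3. Basic estimates

In Sections 3–7, we assume (C) and work on the torus $T=(\mathbb Z/n\mathbb Z)^d$, where $n$ is a large power of $2$. All signal-to-noise ratios stay in a fixed bounded set. The constants $C$ and $c$, and the sequences $\varepsilon_N\to0$, may change from line to line. They never depend on $n$ or on subsets of $T$.

### 3.1. Free energy with variable parameters

Let $u=(t_v,h_v)_{v\in T}$. For any family $(a_v)$, write $\bar a_z=2^{-d}\sum_{v\in z-B}a_v$. From the disorder $\omega_z=(X_z,W_z,Z_z)$, we build $Y_v$ with parameter $t_v$ and $\overline Y_z$ with parameter $\bar h_z$. The Hamiltonian is

$$H_u(x)=\sum_v\Big(\sqrt{\tfrac{2t_v}{N^{p-1}}}\,\tilde x_v\cdot Y_v-\tfrac{t_v}{N^{p-1}}|\tilde x_v|^2\Big)+\sum_z\Big(\sqrt{2\bar h_z}\cdot(x_z^\intercal\overline Y_z)-\bar h_z\cdot(x_z^\intercal x_z)\Big).$$

For a set $\Omega$ of configurations, let

$$F(u;\Omega)=\frac1N\log\int_\Omega e^{H_u}\,\mathrm dP^{\otimes N|T|}.$$

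We write $F(u)$ when there is no restriction, and $\langle\cdot\rangle$ for the Gibbs average. For constant $u=\theta$, set $f_T(\theta)=\mathbb EF(\theta)/|T|$. Two parameters $\theta$ and $\theta'$ are *comparable* if one dominates the other in both coordinates.

Gaussian integration by parts and the Nishimori identity give, as in [7, Section 3],

$$\begin{aligned}\partial_{t_v}\mathbb EF&=\mathbb E\langle\mathsf H(R_v(x,X))\rangle=N^{-p}\,\mathbb E|\langle\tilde x_v\rangle|^2,\\ \nabla_{h_v}\mathbb EF&=\mathbb E\langle R_v(x,X)\rangle=N^{-1}\mathbb E\langle x_{[v]}\rangle^\intercal\langle x_{[v]}\rangle.\end{aligned}\tag{3.1}$$

These formulas hold for any prior on the configuration space. Both derivatives are nondecreasing in $u$, because a weaker observation can be simulated from a stronger one (compare [22]).

**Lemma 3.1.**

1. *Given $(\omega_z)_{z\notin U}$, the variable $F(u)$ is subgaussian with variance proxy $C|U|/N$. If $\Omega$ depends only on $X$, the same holds for $F(u;\Omega)$ as a function of Gaussian noises indexed by $U$, all else being fixed.*
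2. *Let $\theta$ and $\theta'$ be comparable, and let $u$ equal $\theta$ on $S$ and $\theta'$ on $S^c$. Then $\mathbb EF(u)\le|S|f_T(\theta)+|S^c|f_T(\theta')$.*

*Proof.* The squared gradient of $F$ in the noises indexed by $U$ is at most $C|U|/N$. Changing one row of $X$ changes $F(u)$ by at most $C/N$. Gaussian concentration and the bounded difference inequality give (1).

For (2), let $\phi(S)$ be the left side minus the right side. It is translation invariant and vanishes at $\emptyset$ and at $T$. It is supermodular because the derivatives (3.1) are monotone. Hence a union of maximizers of $\phi$ is a maximizer. The translates of a nonempty maximizer cover $T$, so $\max\phi=0$. ∎

### 3.2. Mean-field potentials

The function $\psi$ is convex and $C^1$, and both $\nabla\psi$ and $\nabla\mathsf H$ map $\mathbf S^K_+$ into itself; see [7, Lemmas 3.2 and 4.4]. Let $\mathcal Q$ be the intersection of $\mathbf S_+^K$ with a large closed ball. Since $\nabla\mathsf H(q)\cdot q=p\mathsf H(q)$, the gap between $\mathsf H$ and its tangent at $q$ is

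$$\mathsf D(r,q)=\mathsf H(r)-\nabla\mathsf H(q)\cdot r+(p-1)\mathsf H(q).$$

We also set

$$\mathsf{dev}(q,q')=|\nabla\mathsf H(q)-\nabla\mathsf H(q')|+|\mathsf H(q)-\mathsf H(q')|,$$

$$\Psi_\theta(q)=\psi(h+t\nabla\mathsf H(q))-(p-1)t\mathsf H(q).$$

By (C), we have $\mathsf D(y,q)\ge0$ for $y,q\in\mathcal Q$, and equality implies $\mathsf{dev}(y,q)=0$. Indeed, equality forces $y=q$ if $K=1$. In the convex case, it makes $y$ a minimizer of $\mathsf D(\cdot,q)$, so that $\nabla\mathsf H(y)=\nabla\mathsf H(q)$ and $0=\mathsf D(y,q)=(p-1)(\mathsf H(q)-\mathsf H(y))$.

**Lemma 3.2.** *We have $f(\theta)=\max_{\mathcal Q}\Psi_\theta$, and every maximizer of $\Phi_\theta$ maximizes $\Psi_\theta$. If $t>0$ and $q$ maximizes $\Psi_\theta$, then $y=\nabla\psi(h+t\nabla\mathsf H(q))$ maximizes $\Phi_\theta$ and $\mathsf{dev}(y,q)=0$.*

*Proof.* For any $q$, with $y$ defined as above, Fenchel's inequality and its case of equality give $\Phi_\theta(q)\le\Psi_\theta(q)=\Phi_\theta(y)-t\mathsf D(y,q)$. All the claims follow. ∎

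In particular, if $q$ is the unique maximizer of $\Phi_\theta$, or if $(\theta,q)=(\theta_c,q^\pm)$, then

$$\nabla\psi(h+t\nabla\mathsf H(q))=q.\tag{3.2}$$

### 3.3. Random choices

We write $\mathrm{Ent}$ for the Shannon entropy.

**Lemma 3.3.** *Suppose that $\mathbb Ee^{\Xi_i}\le1$ for all $i$ in a finite set. Then $\mathbb E\,\Xi_I\le\mathrm{Ent}(I)$ for any random index $I$.*

*Proof.* With $p_i=\mathbb P(I=i)$, Jensen's inequality gives $\mathbb E[\Xi_I+\log p_I]\le\log\sum_ip_i\mathbb Ee^{\Xi_i}\le0$. ∎

A random variable $\Xi$ attached to a set $\Gamma\subset T$ is called *negligible* if

$$\mathbb E\exp\big(\sqrt N(\Xi-\varepsilon_N|\Gamma|)\big)\le1.$$

This is a one-sided notion. For a finite family of negligible variables, Lemma 3.3 gives

$$\mathbb E\,\Xi_I\le\varepsilon_N\mathbb E|\Gamma_I|+N^{-1/2}\mathrm{Ent}(I).\tag{3.3}$$

When $x$ is sampled from the Gibbs measure, $\mathbb E$ also averages over $x$. Let $\xi=\xi(x,X)$ take finitely many values, and set $\Omega_i=\{x':\xi(x',X)=i\}$. Since $-\mathbb E\log\langle\mathbf 1_{\Omega_\xi}\rangle=\mathrm{Ent}(\xi\mid\omega)$, we have

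$$\mathbb EF(u)\le\mathbb EF(u;\Omega_\xi)+N^{-1}\mathrm{Ent}(\xi).\tag{3.4}$$

## 4. Cutting interactions

In this section, we compare the system with one in which some interactions are replaced by linear channels. For $\Gamma\subset T$ and $q\in\mathcal Q^\Gamma$, let $u^{\Gamma,q}$ equal $(0,h_v+t_v\nabla\mathsf H(q_v))$ at $v\in\Gamma$, and equal $u_v$ elsewhere. Define

$$F^{\Gamma,q}(u)=F(u^{\Gamma,q})-(p-1)\sum_{v\in\Gamma}t_v\mathsf H(q_v).$$

An overlap need not be positive semidefinite, so we first attach an element of $\mathcal Q$ to it. Let $\mathcal R\subset\mathbb R^{K\times K}$ be a ball containing all overlaps.

**Lemma 4.1.** *For each $r\in\mathcal R$, there are $Q=Q(r)$ and $\check Q=\check Q(r)$ in $\mathcal Q$, and $\alpha,\beta\in\mathbb R^{K\times2K}$, such that*

$$\alpha\alpha^\intercal=\nabla\mathsf H(\check Q),\qquad\beta\beta^\intercal=\nabla\mathsf H(Q),\qquad2(\alpha\beta^\intercal)\cdot r=p\mathsf H(\check Q)+p\mathsf H(Q).$$

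*Moreover, $\mathsf s(r):=\mathsf H(\check Q)+\mathsf H(Q)-2\mathsf H(r)$ satisfies $|\mathsf H(r)-\mathsf H(Q)|^2\le C\mathsf s(r)$.*

*Proof.* Let $(\check Q,Q)$ minimize $\mathsf H(a)+\mathsf H(b)$ subject to $\begin{pmatrix}a&r\\r^\intercal&b\end{pmatrix}\ge0$. By the positivity in (C), a minimizer exists and is bounded uniformly in $r$. By first-order optimality, it also minimizes $\nabla\mathsf H(\check Q)\cdot a+\nabla\mathsf H(Q)\cdot b$ under the same constraint.

This semidefinite program is strictly feasible, so its dual optimum is attained. Hence there is $g$ with

$$\begin{pmatrix}\nabla\mathsf H(\check Q)&g\\g^\intercal&\nabla\mathsf H(Q)\end{pmatrix}\ge0,\qquad2g\cdot r=p\mathsf H(\check Q)+p\mathsf H(Q).$$

Take $\alpha$ and $\beta$ to be the two block rows of the square root of this matrix.

Finally, the constraint allows us to write $\check Q=y^\intercal y$, $Q=y'^\intercal y'$ and $r=y^\intercal y'$. With $\tilde y=y^{\otimes p}A$ and $\tilde y'=y'^{\otimes p}A$, we have $\mathsf s(r)=|\tilde y-\tilde y'|^2$ and $\mathsf H(r)-\mathsf H(Q)=(\tilde y-\tilde y')\cdot\tilde y'$. ∎

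**Proposition 4.2** (Cutting and gluing). *There is a constant $C_1$ such that the following holds for all $u$, $\Gamma$ and $q\in\mathcal Q^\Gamma$.*

1. *The variable $F^{\Gamma,q}(u)-F(u)$ is negligible.*
2. *Let $r\in\mathcal R^\Gamma$. Let $\Omega$ depend only on $X$, and suppose that $|R_v(x,X)-r_v|\le N^{-1/2}$ for all $x\in\Omega$ and $v\in\Gamma$. Then the following variable is negligible:*

$$F(u;\Omega)-F^{\Gamma,q}(u)+\sum_{v\in\Gamma}t_v\Big(\mathsf s(r_v)-C_1\mathsf{dev}(Q(r_v),q_v)\Big).$$

### 4.1. Proof of Proposition 4.2

We may assume that $\Gamma\ne\emptyset$ and that $N$ is large. Sums over $v$ run over $\Gamma$. Let $\mathbb E_\Gamma$ denote the average over $(W_v)_{v\in\Gamma}$ and $(Z_z)_{z\in\Gamma+B}$.

*Proof of (1).* Let $\nu$ be a probability measure on configurations. Let $a_\nu(y)$ be the expected log-partition function of the observations $(Y_v)_{v\in\Gamma}$ and $(\overline Y_z)_{z\in\Gamma+B}$, when the reference measure is $\nu$ and the signal is $y$. Let $b_\nu(y)$ be the same quantity for $u^{\Gamma,q}$, minus $N(p-1)\sum_vt_v\mathsf H(q_v)$. If $\mu$ is the posterior given all the other observations, then

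$$N\,\mathbb E_\Gamma\big[F^{\Gamma,q}(u)-F(u)\big]=b_\mu(X)-a_\mu(X).$$

Step 1. We show that, for every $\nu$,

$$\int(b_\nu-a_\nu)\,\mathrm d\nu\le\varepsilon_NN|\Gamma|.\tag{4.1}$$

Interpolate linearly between $u^{\Gamma,q}$ and $u$, with prior $\nu$. By (3.1), the left side of (4.1) equals

$$-N\int_0^1\sum_vt_v\,\mathbb E\langle\mathsf D(R_v(x,x'),q_v)\rangle_s\,\mathrm ds,$$

where $x$ and $x'$ are replicas. This is nonpositive if $\mathsf H$ is convex.

If $K=1$, we only have $\mathsf D(r,q)\ge-Cr_-$. In this case, add to the side channel at each $z\in\Gamma+B$ an independent signal-to-noise ratio $\kappa_z$, uniform on $[0,N^{-1/2}]$. This changes the two endpoints by at most $C\sqrt N|\Gamma|$. Let $\Sigma_z$ be the posterior covariance of $x_z$. The standard identity $\partial_{\kappa_z}\mathbb E|\langle x_z\rangle|^2=2\mathbb E|\Sigma_z|^2$ gives $\mathbb E|\Sigma_z|^2\le CN^{3/2}$ after averaging over $\kappa_z$.

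Under $\langle\cdot\rangle$, the variable $x_z\cdot x'_z/N$ has nonnegative mean and variance at most $C|\Sigma_z|/N$. Thus $\mathbb E\langle(R_v)_-\rangle\le CN^{-1/8}$, and (4.1) follows.

Step 2. We turn (4.1) into a tail bound. Let $E=\{b_\mu-a_\mu\ge\varepsilon_NN|\Gamma|+\lambda\}$, suppose that $\mu(E)>0$, and take $\nu=\mu(\cdot\mid E)$. Restricting the integral to $E$ gives $a_\mu\ge a_\nu+\log\mu(E)$. Nonnegativity of relative entropy gives $\int b_\mu\,\mathrm d\nu\le\int b_\nu\,\mathrm d\nu$. Hence

$$\varepsilon_NN|\Gamma|+\lambda\le\int(b_\mu-a_\mu)\,\mathrm d\nu\le\varepsilon_NN|\Gamma|-\log\mu(E),$$

and so $\mu(E)\le e^{-\lambda}$.

The conditional law of $X$ given the other observations is $\mu$, so this is a tail bound for $b_\mu(X)-a_\mu(X)$. By Lemma 3.1, $F(u)$ and $F^{\Gamma,q}(u)$ differ from their $\mathbb E_\Gamma$-averages by subgaussian variables with proxy $C|\Gamma|/N$. Hölder's inequality completes the proof. ∎

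*Proof of (2).* Write $Q_v,\check Q_v,\alpha_v,\beta_v$ for the matrices attached to $r_v$. Now let $\mathcal Z$ and $\mu$ be the partition function and Gibbs measure of $u$ with $(Y_v)_{v\in\Gamma}$ deleted. Take new standard Gaussian matrices $Z'_v$, and set

$$\gamma_1(x)=\sum_v\sqrt{\tfrac{2t_v}{N^{p-1}}}\,\tilde x_v\cdot W_v,\qquad\gamma_2(x)=\sum_v\sqrt{2t_v}\,(x_{[v]}\alpha_v)\cdot Z'_v,$$

$$I_i=\log\int_\Omega e^{\gamma_i-\frac12\mathrm{Var}\,\gamma_i}\,\mathrm d\mu,\qquad i=1,2.$$

The constraint on $\Omega$ gives

$$NF(u;\Omega)\le\log\mathcal Z+I_1+2N\sum_vt_v\mathsf H(r_v)+C\sqrt N|\Gamma|.\tag{4.2}$$

Step 1. Let $\mathbb E'$ average over $(W_v,Z'_v)_{v\in\Gamma}$. We claim that

$$\mathbb E'I_1\le\mathbb E'I_2+N(p-1)\sum_vt_v\mathsf H(\check Q_v)+\varepsilon_NN|\Gamma|.\tag{4.3}$$

Along the interpolation $\sqrt s\,\gamma_1+\sqrt{1-s}\,\gamma_2$, the derivative in $s$ is

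$$N\sum_vt_v\Big((p-1)\mathsf H(\check Q_v)-\mathbb E'\langle\mathsf D(R_v(x,x'),\check Q_v)\rangle_s\Big).$$

This proves (4.3) when $\mathsf H$ is convex.

For $K=1$, we use Talagrand's positivity principle in the form of [24, Theorem 1]. For each $\epsilon>0$, it provides a process $g$ on the unit sphere of any dimension, which is a mixture of centered Gaussian processes of variance at most $C_\epsilon$. If any probability measure on the sphere is reweighted by $e^g$, then two independent samples have scalar product at most $-\epsilon$ with averaged probability at most $\epsilon$. The constant $C_\epsilon$ depends neither on the measure nor on the dimension.

Add independent copies $g_v(x_{[v]}/|x_{[v]}|)$, $v\in\Gamma$, to the exponent, with any convention when $x_{[v]}=0$. By Jensen's inequality, the endpoints change by at most $C_\epsilon|\Gamma|$. Applying the principle to $g_v$, with everything else fixed, bounds the average of $\langle(R_v(x,x'))_-\rangle_s$ by $C\epsilon$. Letting $\epsilon\to0$ slowly with $N$ proves (4.3).

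Step 2. Introduce the observations $Y'_v=\sqrt{2t_v}\,X_{[v]}\beta_v+Z'_v$, and set

$$\Lambda_\alpha=\int\exp\sum_v\Big(\sqrt{2t_v}\,(x_{[v]}\alpha_v)\cdot Y'_v-t_v|x_{[v]}\alpha_v|^2\Big)\mu(\mathrm dx).$$

Define $\Lambda_\beta$ in the same way, with the same $Y'$. The exponent in $\Lambda_\alpha$ equals

$$\gamma_2-\tfrac12\mathrm{Var}\,\gamma_2+2N\sum_vt_v(\alpha_v\beta_v^\intercal)\cdot R_v(x,X).$$

Restrict this integral to $\Omega$, and use (4.2), (4.3) and Lemma 4.1. We obtain

$$\mathbb E'F(u;\Omega)\le\frac1N\mathbb E'\log(\mathcal Z\Lambda_\alpha)-\sum_vt_v\big((p-1)\mathsf H(Q_v)+\mathsf s(r_v)\big)+\varepsilon_N|\Gamma|.\tag{4.4}$$

Step 3. Given the observations that define $\mu$, the variable $Y'$ has density $\Lambda_\beta$ with respect to the standard Gaussian measure. Since $\Lambda_\alpha$ is also a probability density, $\mathbb E[\Lambda_\alpha/\Lambda_\beta]=1$.

Next, fix everything except $Z'$ and $(Z_z)_{z\in\Gamma+B}$. Then $\frac1N\log(\mathcal Z\Lambda_\beta)$ has the same law as $F(u^{\Gamma,Q})$, because the two Hamiltonians have the same mean and covariance. Also, Gaussian interpolation between the side channels gives

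$$\mathbb E_\Gamma F^{\Gamma,Q}(u)\le\mathbb E_\Gamma F^{\Gamma,q}(u)+C_1\sum_vt_v\mathsf{dev}(Q_v,q_v).$$

By these facts and (4.4), the variable in (2) is bounded by the sum of $\varepsilon_N|\Gamma|$, of $\frac1N\log(\Lambda_\alpha/\Lambda_\beta)$, and of four centered terms. Up to sign, the latter are the fluctuations of

$$F(u;\Omega),\qquad\tfrac1N\log\Lambda_\alpha,\qquad\tfrac1N\log(\mathcal Z\Lambda_\beta),\qquad F^{\Gamma,q}(u)$$

around the Gaussian averages just used. Each is subgaussian with proxy $C|\Gamma|/N$. Hölder's inequality completes the proof. ∎

### 4.2. Local mean-field behavior

Fix an $N^{-1/2}$-net of $\mathcal R$ with at most $N^C$ points. For $x$ sampled from the Gibbs measure at a constant parameter $\theta$, let $r_v$ be a point of the net nearest to $R_v(x,X)$, chosen by a fixed rule. From now on, $Q_v=Q(r_v)$.

For $q\in\mathcal Q^T$, set $k_v=h+t\nabla\mathsf H(q_v)$ and

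$$\mathcal E^\theta_z(q)=f(\theta)-\psi(\bar k_z)+(p-1)t\,\overline{\mathsf H(q)}_z.$$

By convexity of $\psi$ and Lemma 3.2,

$$\mathcal E^\theta_z(q)\ge2^{-d}\sum_{v\in z-B}\big(f(\theta)-\Psi_\theta(q_v)\big)\ge0.\tag{4.5}$$

**Corollary 4.3.** *For every $\theta$,*

$$|f_T(\theta)-f(\theta)|+\mathbb E\,\mathcal E_0^\theta(Q)+t\,\mathbb E\,\mathsf s(r_0)\le\varepsilon_N.\tag{4.6}$$

*For every $\Gamma\subset T$ and every constant $q\in\mathcal Q$,*

$$\big|\mathbb EF^{\Gamma,q}(\theta)-\mathbb EF(\theta)\big|\le\big(C_1t\,\mathbb E\,\mathsf{dev}(Q_0,q)+\varepsilon_N\big)|\Gamma|.\tag{4.7}$$

*Proof.* Proposition 4.2(1) gives $\mathbb EF^{\Gamma,q}(\theta)\le\mathbb EF(\theta)+\varepsilon_N|\Gamma|$. For the other half of (4.7), use (3.4), Proposition 4.2(2) and (3.3) with $\xi=(r_v)_{v\in\Gamma}$. Its entropy is at most $C|\Gamma|\log N$.

Since $\mathbb EF^{T,q}(\theta)=|T|\Psi_\theta(q)$, the first bound also gives $f_T\ge f-\varepsilon_N$. Now repeat the second argument with $\Gamma=T$ and $q_v=Q_v$. For a fixed profile $q$, the variable $F^{T,q}(\theta)$ has mean $\sum_z(f(\theta)-\mathcal E_z^\theta(q))$ and negligible fluctuation. Therefore

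$$f_T(\theta)\le f(\theta)-\mathbb E\,\mathcal E_0^\theta(Q)-t\,\mathbb E\,\mathsf s(r_0)+\varepsilon_N,$$

and (4.6) follows. ∎

## 5. Free energy of a region in a pure phase

The estimate (4.6) has an error proportional to the volume, which is too large for a Peierls argument. Here we obtain an error proportional to the boundary, with a small constant.

For a pair $\pi=(\theta,q)$ with $q\in\mathcal Q$, and for $U\subset T$, define

$$G_\pi(U)=F^{T\setminus U,q}(\theta)-F^{T,q}(\theta),\qquad g_\pi=\frac{\mathbb EG_\pi(T)}{|T|}=f_T(\theta)-\Psi_\theta(q).$$

The sites outside $U+B$ are decoupled and contribute equally to the two terms. Hence $G_\pi(U)$ depends only on $(\omega_z)_{z\in U+B}$.

A *splitting* is a pair $(S,\Gamma)$ of subsets of $T$ such that $\Gamma$ contains every site within distance $1$ of both $S$ and $S^c$. We set $U^+=S\setminus\Gamma$ and $U^-=S^c\setminus\Gamma$. Then $U^++B\subset S$ and $U^-+B\subset S^c$.

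Suppose that $(u_v,q_v)=\pi$ within distance $1$ of $U^+$, and that $(u_v,q_v)=\pi'$ within distance $1$ of $U^-$. Then the cut system factorizes, and

$$F^{\Gamma,q}(u)=F^{T,q}(u)+G_\pi(U^+)+G_{\pi'}(U^-).\tag{5.1}$$

**Proposition 5.1.** *For every $\epsilon>0$, there are $\delta_0>0$ and $N_0$ with the following property. Let $N\ge N_0$, $\sigma\in\{-,+\}$, $\theta=(t,h_c)$ and $\pi=(\theta,q^\sigma)$. Suppose that $|t-t_c|\le\delta_0$, and that $\mathbb E\,\mathsf{dev}(Q_0,q^\sigma)\le\delta_0$ at the parameter $\theta$. Then $|g_\pi|\le\epsilon$, and for every splitting,*

$$\big|\mathbb EG_\pi(U^\pm)-g_\pi|U^\pm|\big|\le\epsilon|\Gamma|.$$

*Proof.* Fix the splitting. For a general pair $\pi=((t,h),q)$, write

$$D_\pi(U)=\mathbb EG_\pi(U)-g_\pi|U|,\qquad\iota(\pi)=t\,\mathbb E\,\mathsf{dev}(Q_0,q)+\varepsilon_N,\qquad k(\pi)=h+t\nabla\mathsf H(q).$$

The expectation in $\iota(\pi)$ is taken at the parameter $\theta=(t,h)$. For fixed $\pi$, (4.5), (4.6), Lemma 3.2 and compactness give

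$$\limsup_{N\to\infty}\,\sup_n\,\iota(\pi)\le t\max\{\mathsf{dev}(y,q):y\text{ maximizes }\Phi_\theta\}.\tag{5.2}$$

Step 1. We compare two pairs $\pi=(\theta,q)$ and $\pi'=(\theta',q')$ whose parameters are comparable. With $k=k(\pi)$ and $k'=k(\pi')$, set

$$j(\pi,\pi')=(k-k')\cdot\big(\nabla\psi(k)-\nabla\psi(k')\big).$$

We claim that

$$|D_\pi(U^\pm)-D_{\pi'}(U^\pm)|\le\big(j(\pi,\pi')+C\iota(\pi)+C\iota(\pi')\big)|\Gamma|.\tag{5.3}$$

By (4.7) with $\Gamma=T$, we have $|g_\pi|\le C\iota(\pi)$, and likewise for $\pi'$. By (4.7) and (5.1),

$$D_{\pi'}(U^+)+D_{\pi'}(U^-)=\mathbb EF^{\Gamma,q'}(\theta')-\mathbb EF(\theta')+g_{\pi'}|\Gamma|\ge-C\iota(\pi')|\Gamma|.\tag{5.4}$$

Now let $(u_v,\hat q_v)$ equal $\pi$ on $S$ and $\pi'$ on $S^c$. On the segment $[k,k']$, the function $\psi$ lies below its chord by at most $j(\pi,\pi')$. Moreover, $z-B$ meets both $S$ and $S^c$ only if $z\in\Gamma$. Thus

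$$\mathbb EF^{T,\hat q}(u)\ge|S|\Psi_\theta(q)+|S^c|\Psi_{\theta'}(q')-j(\pi,\pi')|\Gamma|.$$

On the other hand, Proposition 4.2(1) and Lemma 3.1(2) give

$$\mathbb EF^{\Gamma,\hat q}(u)\le|S|f_T(\theta)+|S^c|f_T(\theta')+\varepsilon_N|\Gamma|.$$

Together with (5.1), these two bounds yield

$$D_\pi(U^+)+D_{\pi'}(U^-)\le\big(j(\pi,\pi')+C\iota(\pi)+C\iota(\pi')\big)|\Gamma|.$$

Subtracting (5.4) gives one of the inequalities in (5.3). The others follow by exchanging $\pi$ with $\pi'$, and $S$ with $S^c$.

Step 2. Let $q=q^\sigma$, and consider the characteristic

$$\theta(s)=\big((1-s)t_c,\ h_c+st_c\nabla\mathsf H(q)\big),\qquad\pi(s)=(\theta(s),q),\qquad s\in[0,1].$$

At $s=1$ there is no interaction, so $D_{\pi(1)}=0$. Up to a constant, $\Phi_{\theta(s)}$ equals $\Phi_{\theta_c}-st_c\mathsf D(\cdot,q)$. Hence $q$ is its unique maximizer for $s>0$. The parameters $\theta(s)$ need not be comparable to one another, so we pass through intermediate points.

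Fix $s_0\in(0,1)$, and divide $[s_0,1]$ at points $s_i$ with spacing $\eta$. Choose $\theta_i$ that dominates $\theta(s_i)$ and $\theta(s_{i+1})$, lies within $C\eta$ of them, and is an interior point of differentiability of the convex function $f$. Then $\Phi_{\theta_i}$ has a unique maximizer $y_i$. By compactness, $\max_i|y_i-q|\to0$ as $\eta\to0$.

Set $\pi_i=(\theta_i,y_i)$, and let $s\in\{s_i,s_{i+1}\}$. Since $\Phi_{\theta_i}(y_i)\ge\Phi_{\theta_i}(q)$, we have

$$st_c\mathsf D(y_i,q)\le\Phi_{\theta(s)}(q)-\Phi_{\theta(s)}(y_i)\le C\eta|y_i-q|.$$

The polynomial $\lambda\mapsto\mathsf D(q+\lambda(y_i-q),q)$ has degree at most $p$, and it is nonnegative and nondecreasing on $[0,1]$. Its derivative at $1$ is therefore at most $C$ times its value at $1$, that is,

$$(\nabla\mathsf H(y_i)-\nabla\mathsf H(q))\cdot(y_i-q)\le C\mathsf D(y_i,q).$$

By (3.2), $\nabla\psi(k(\pi_i))=y_i$ and $\nabla\psi(k(\pi(s)))=q$. The last two displays then give

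$$j(\pi_i,\pi(s))\le Cs_0^{-1}\eta|y_i-q|.$$

Apply (5.3) along the chain $\pi(s_0),\pi_0,\pi(s_1),\pi_1,\dots,\pi(1)$. The terms $j$ sum to at most $Cs_0^{-1}\max_i|y_i-q|$. For fixed $\eta$, the terms $\iota$ tend to $0$ by (5.2). Letting $N\to\infty$ and then $\eta\to0$, we obtain, for each fixed $s_0$,

$$|D_{\pi(s_0)}(U^\pm)|\le o(1)|\Gamma|\qquad\text{as }N\to\infty,$$

uniformly over tori and splittings.

Step 3. It remains to join the pair $\pi$ of the statement to $\pi(s_0)$. Let $\pi'=(\theta',q)$, where

$$\theta'=\begin{cases}\big((1-s_0)t_c,\ h_c\big)&\text{if }\sigma=-,\\ \big((1+s_0)t_c,\ h_c+s_0t_c\nabla\mathsf H(q^+)\big)&\text{if }\sigma=+.\end{cases}$$

If $\delta_0\le s_0t_c$, then $\theta'$ is comparable to both $\theta$ and $\theta(s_0)$, and the two corresponding terms $j$ are at most $Cs_0$.

If $\sigma=-$, every maximizer $y$ of $\Phi_{\theta'}$ satisfies $\mathsf H(y)\le\mathsf H(q^-)$. If $\sigma=+$, it satisfies

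$$\mathsf H(y)+\nabla\mathsf H(q^+)\cdot y\ge\mathsf H(q^+)+\nabla\mathsf H(q^+)\cdot q^+.$$

In each case the inequality fails at the other maximizer of $\Phi_{\theta_c}$, because $e^-<e^+$ and $\mathsf D(q^-,q^+)\ge0$. Hence these maximizers tend to $q$ as $s_0\to0$. By (5.2), $\iota(\pi')$ is small when $s_0$ is small and $N$ is large.

Finally, $\iota(\pi)\le C\delta_0+\varepsilon_N$. We apply (5.3) twice, and choose $s_0$, $\delta_0$ and $N_0$ in this order. ∎

## 6. Contours

In this section, $d\ge3$. We attach a splitting to each profile $(Q_v)_{v\in T}$, and we bound its energy and entropy. We write $\mathcal E_z=\mathcal E^{\theta_c}_z$.

### 6.1. The Peierls bound

Suppose that $\mathcal E_z(q)=0$. By (4.5) and Lemma 3.2, each $v\in z-B$ satisfies $\mathsf{dev}(q_v,q^\sigma)=0$ for some sign $\sigma$. This sign does not depend on $v$. Indeed, with $k^\pm=h_c+t_c\nabla\mathsf H(q^\pm)$, (3.2) gives

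$$(k^+-k^-)\cdot\big(\nabla\psi(k^+)-\nabla\psi(k^-)\big)=t_c\big(\mathsf D(q^+,q^-)+\mathsf D(q^-,q^+)\big)>0.$$

So $\psi$ is not affine on $[k^-,k^+]$, and the first inequality in (4.5) would be strict if both signs occurred. By compactness, for each $\epsilon>0$ there is $C_\epsilon$ such that

$$\min_\sigma\max_{v\in z-B}\mathsf{dev}(q_v,q^\sigma)\le\epsilon+C_\epsilon\mathcal E_z(q),\qquad q\in\mathcal Q^T.\tag{6.1}$$

Partition $T$ into blocks of side $M$, a large power of $2$. For a block $\square$, let $\square^*$ be its $M/4$-neighborhood. Given $\zeta>0$, we say that $\square$ has *type* $\sigma$ if

$$\sum_{v\in\square^*}\mathsf{dev}(Q_v,q^\sigma)\le(\zeta M)^d.$$

A block with no type is *bad*. For small $\zeta$, the type is unique. Touching blocks cannot have opposite types, since their neighborhoods share at least $(M/2)^d$ sites.

**Lemma 6.1.** *There is $c>0$ such that, for every $\zeta$ and all $M$ large in terms of $\zeta$, each bad block satisfies $\sum_{z\in\square^*}\mathcal E_z(Q)\ge c(\zeta M)^{d-1}$.*

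*Proof.* Call this sum $E$. Label each $v\in\square^*$ by a sign that minimizes $\mathsf{dev}(Q_v,q^\pm)$. By (6.1), at most $CE$ nearest-neighbor edges of $\square^*$ join different labels. By the isoperimetric inequality in a cube, the minority label occupies at most $CE^{d/(d-1)}$ sites. For the majority label $\sigma$, (6.1) gives

$$\sum_{v\in\square^*}\mathsf{dev}(Q_v,q^\sigma)\le\epsilon|\square^*|+C_\epsilon E+CE^{d/(d-1)}.$$

Suppose that $E<c(\zeta M)^{d-1}$ with $c$ small. Then the right side is at most $(\zeta M)^d$ once $\epsilon$ is small and $M$ is large, so the block is not bad. ∎

A *cluster* is a connected component of bad blocks. Its *size* is the side, counted in blocks, of a smallest cube of blocks containing it. Fix an integer $\ell\ge1$, with $n$ large in terms of $\ell$ and $M$. A cluster is *large* if its size is at least $\ell$, and *small* otherwise. Let $\mathcal B\subset T$ be the union of the large clusters, and let $b_0$ be its number of blocks.

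We now erase the small clusters. Give each bad block the sign $+$, and each other block its type. A *wall* is a pair of face-adjacent blocks with different signs. Each wall contains a bad block, and so belongs to exactly one cluster.

The bad blocks of any $2\times\dots\times2$ array of blocks lie in a single cluster. Hence each elementary square of the block lattice contains an even number of walls of a given cluster. It follows that the walls of a small cluster $\mathcal C$ form the edge boundary of a set of blocks $I_{\mathcal C}$, contained in a smallest cube containing $\mathcal C$.

Flip the signs in $I_{\mathcal C}$, successively for all small $\mathcal C$. Only the walls of large clusters remain. Let $\sigma(v)$ be the resulting sign of the block containing $v$, and set $S=\{v:\sigma(v)=+\}$.

No block touching a large cluster $\mathcal C'$ is flipped. Indeed, the indicator of $I_{\mathcal C}$ is constant on each $2\times\dots\times2$ array that meets $\mathcal C'$. It is therefore constant on $\mathcal C'$ and its neighbors. This constant is zero, because $\mathcal C'$ does not fit in a cube of side less than $\ell$.

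Consequently, each site $v$ with $1\le\mathrm{dist}(v,\mathcal B)\le M$ lies in a block of type $\sigma(v)$. Choose the smallest $j\in(M/2,M]$ that minimizes the sum below. By averaging over $j$,

$$\sum_{\mathrm{dist}(v,\mathcal B)=j}\mathsf{dev}(Q_v,q^{\sigma(v)})\le C\zeta^dM^{d-1}b_0.\tag{6.2}$$

Define

$$\Gamma=\{v:\mathrm{dist}(v,\mathcal B)\le j\},\qquad\hat Q_v=\begin{cases}Q_v&\text{if }\mathrm{dist}(v,\mathcal B)<j,\\q^{\sigma(v)}&\text{otherwise.}\end{cases}$$

Then $(S,\Gamma)$ is a splitting, and $\hat Q_v=q^\pm$ within distance $1$ of $U^\pm$. Each component of $\Gamma$ has at least $\ell$ sites, and $|\Gamma|\le(3M)^db_0$.

The profiles $\hat Q$ and $Q$ agree within distance $M/2$ of $\mathcal B$, and the sets $\square^*$ have bounded overlap. Hence Lemma 6.1 gives $\sum_{z\in\Gamma}\mathcal E_z(\hat Q)\ge c\zeta^{d-1}M^{d-1}b_0$. For small $\zeta$, this dominates (6.2). We fix $\zeta$ and then $M$ accordingly, and obtain $\tau>0$, independent of $N$, $n$ and $\ell$, such that

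$$\sum_{z\in\Gamma}\mathcal E_z(\hat Q)-2t_cC_1\sum_{v\in\Gamma}\mathsf{dev}(Q_v,\hat Q_v)\ge\tau|\Gamma|.\tag{6.3}$$

When $Q$ is random, let $P_\ell=\mathbb E|\Gamma|/|T|$. Let $m_\ell$ be the expected fraction of blocks lying in some $I_{\mathcal C}$ with $\mathcal C$ small. A cluster of size $i$ encloses at most $i^d$ blocks, and it counts as large when the threshold is $i$. Hence

$$m_\ell\le\sum_{i<\ell}i^dP_i.\tag{6.4}$$

### 6.2. Entropy and fluctuations

The next result is an averaged form of the coarse-graining estimate of [12]. It is the step that fails for $d=2$.

**Proposition 6.2.** *Let $n\ge\ell^{d+2}$, and let $(S,\Gamma)$ be a random splitting such that each component of $\Gamma$ has at least $\ell$ sites. Set $V=\mathbb E|\Gamma|+\ell^{-d-2}|T|$. Then $\mathrm{Ent}(S,\Gamma)\le CV$.*

*Moreover, let $(\Xi_U)_{U\subset T}$ be random variables, possibly dependent on $S$, such that*

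$$\mathbb E\exp\big(\lambda(\Xi_U-\Xi_{U'})\big)\le\exp\big(\lambda^2|U\triangle U'|\big)\qquad\text{for all }\lambda,U,U'.$$

*Then $\mathbb E[\Xi_S-\Xi_\emptyset]\le CV$.*

*Proof.* For random finite sets $I\subset J$ and $\lambda\ge0$, the Gibbs variational principle gives

$$\mathrm{Ent}(I\mid J)\le\lambda\mathbb E|I|+e^{-\lambda}\mathbb E|J|.\tag{6.5}$$

A *$k$-cube* is a dyadic cube of side $2^k$. Let $k_0=\lfloor\log_2\ell\rfloor$, and note that $V\ge n^{d-1}\ge n^2$.

Step 1. Let $\Gamma_k$ be the set of $k$-cubes that meet $\Gamma$. A component with $m$ sites is covered by a walk of at most $2m$ steps, so $|\Gamma_k|\le C2^{-k}|\Gamma|$ for $k\le k_0$. Applying (6.5) with $\lambda=(d+3)\log\ell$ gives $\mathrm{Ent}(\Gamma_{k_0})\le C(k_0+1)2^{-k_0}V$. Since $\mathrm{Ent}(\Gamma_k\mid\Gamma_{k+1})\le2^d\,\mathbb E|\Gamma_{k+1}|$, it follows that

$$\mathrm{Ent}(\Gamma_k)\le C(k+1)2^{-k}V,\qquad k\le k_0.\tag{6.6}$$

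Step 2. Let $S_k$ be the union of the $k$-cubes in which $S$ has a strict majority. The set $S$ has at most $d|\Gamma|$ boundary edges, so the $L^1$ Poincaré inequality gives $|S\triangle S_k|\le C2^k|\Gamma|$.

Let $I_k$ be the set of pairs of face-adjacent $k$-cubes with exactly one member in $S_k$. By the same inequality, the union of such a pair contains at least $c2^{k(d-1)}$ boundary edges of $S$. Since $d\ge3$, we get $|I_k|\le C4^{-k}|\Gamma|$.

We now choose a set $J_k\supset I_k$.

- If $2k\le k_0$, let $J_k$ consist of the pairs with a member inside a cube of $\Gamma_{2k}$. Then $|J_k|\le C2^{kd}|\Gamma|$, and $\mathrm{Ent}(J_k)\le C(k+1)4^{-k}V$ by (6.6).
- If $2k>k_0$, let $J_k$ consist of all pairs. Then $\ell<4^k$, so $|J_k|\le d\,4^{k(d+2)}V$.

The set $S_k$ is determined by $I_k$ and one bit, and $4^{-k}V\ge1$. In both cases, (6.5) with $\lambda=Ck$ therefore yields

$$\mathrm{Ent}(S_k)\le C(k+1)4^{-k}V,\qquad0\le k\le\log_2n.\tag{6.7}$$

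Taking $k=0$ in (6.6) and (6.7) proves the first claim.

Step 3. By Lemma 3.3, for $\lambda=2^{-3k/2}$,

$$\mathbb E[\Xi_{S_k}-\Xi_{S_{k+1}}]\le\lambda\,\mathbb E|S_k\triangle S_{k+1}|+\lambda^{-1}\mathrm{Ent}(S_k,S_{k+1})\le C(k+1)2^{-k/2}V.$$

These bounds are summable in $k$. At $k=\log_2n$, we have $S_k\in\{\emptyset,T\}$, and $\mathbb E|\Xi_T-\Xi_\emptyset|\le C|T|^{1/2}\le CV$. ∎

## 7. Discontinuity in dimension three and higher

We now prove Theorem 2.1. The main estimate applies when the two pure phases occur at two nearby values of $t$, and it bounds the free energy at their midpoint. We state it, deduce the theorem, and then give its proof. Let $\delta_0$ be given by Proposition 5.1 for $\epsilon=\tau/8$.

**Proposition 7.1.** *Let $a=a_N<b=b_N$ both tend to $t_c$. Set*

$$w=b-a,\qquad t=\tfrac12(a+b),\qquad\theta^-=(a,h_c),\qquad\theta=(t,h_c),\qquad\theta^+=(b,h_c).$$

*Suppose that $\mathbb E\,\mathsf{dev}(Q_0,q^\pm)\le\delta_0$ at $\theta^\pm$ on all large tori. Construct the contours from a sample at $\theta$, and let $\rho=\mathbb E|S|/|T|$. Then there is $\eta_N\to0$ such that, for all large $N$, all $\ell\ge1$, and all $n$ large in terms of $N$ and $\ell$,*

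$$\begin{aligned}f_T(\theta)+\frac w2\big(\rho e^+-(1-\rho)e^-\big)+\frac\tau4P_\ell\le{}&\rho f_T(\theta^+)+(1-\rho)f_T(\theta^-)\\&+\eta_N\ell^{-d-2}+w(\eta_N+Cm_\ell).\end{aligned}$$

*Proof of Theorem 2.1.* By (4.6) and Lemma A.1, the convex functions $t\mapsto\psi(h_c)+\int_0^te_N$ converge to $f(\cdot,h_c)$. For small $\delta>0$, define

$$t_N^-=\sup\{t:e_N(t)\le e^-+\delta\},\qquad t_N^+=\inf\{t:e_N(t)\ge e^+-\delta\},$$

and let $t_N=\sup\{t:e_N(t)\le(e^-+e^+)/2\}$. Then $t_N^-\le t_N\le t_N^+$. By convexity, all three tend to $t_c$, and

$$\liminf_{N\to\infty}e_N(t_N)\ge e^-,\qquad\limsup_{N\to\infty}e_N(t_N+)\le e^+.$$

It suffices to show that $t_N^-=t_N^+$ for all large $N$. Indeed, this gives $e_N(t_N)\le e^-+\delta$ and $e_N(t_N+)\ge e^+-\delta$, and $\delta$ is arbitrary.

Suppose instead that $t_N^-<t_N^+$ along a subsequence. On $(t_N^-,t_N^+)$, we have $e^-+\delta<e_N<e^+-\delta$. By Lemma A.1, we can choose $a<t_N^-$ and $b>t_N^+$ so close to these points that $a,b\to t_c$ and, on all large tori,

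$$f_T(\theta^+)-f_T(\theta)\le\frac w2\Big(e^+-\frac\delta2\Big),\qquad f_T(\theta)-f_T(\theta^-)\ge\frac w2\Big(e^-+\frac\delta2\Big).\tag{7.1}$$

We check the hypothesis of Proposition 7.1. At $\theta^-$, (3.1) and Lemma A.1 give $\mathbb E\,\mathsf H(R_0(x,X))\le e^-+2\delta$ on large tori. By (4.6), (6.1) and Lemma 4.1, both $\mathsf H(R_0(x,X))-\mathsf H(Q_0)$ and $\min_\sigma\mathsf{dev}(Q_0,q^\sigma)$ tend to $0$ in $L^1$. Hence

$$\mathbb E\,\mathsf{dev}(Q_0,q^-)\le C\delta+o(1)\le\delta_0$$

when $\delta$ is small and $N$ is large. The same argument applies at $\theta^+$.

Combining Proposition 7.1 with (7.1), we obtain, for large $N$,

$$\frac{\delta w}8+\frac\tau4P_\ell\le\eta_N\ell^{-d-2}+Cwm_\ell.\tag{7.2}$$

Fix such an $N$ with $8C\eta_N/\tau\le\delta/16$. Fix any $\ell_0$, and take the torus large. We show by induction that, for all $\ell\le\ell_0$,

$$\frac{\delta w}{16}+\frac\tau4P_\ell\le\eta_N\ell^{-d-2}.\tag{7.3}$$

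If (7.3) holds for all $i<\ell$, then (6.4) gives $m_\ell\le4\eta_N\tau^{-1}\sum_ii^{-2}\le8\eta_N/\tau$. Thus (7.2) implies (7.3) for $\ell$.

In particular, $\delta w/16\le\eta_N\ell_0^{-d-2}$ for every $\ell_0$. This contradicts $w>0$. ∎

### 7.1. Proof of Proposition 7.1

Throughout, $o(1)$ tends to $0$ as $N\to\infty$, uniformly in $\ell$ and $n$. Let $x$ be the sample at $\theta$, and set

$$\xi=\big(S,\Gamma,(r_v,\hat Q_v)_{v\in\Gamma}\big),\qquad V=(P_\ell+\ell^{-d-2})|T|,\qquad\pi^\pm=(\theta^\pm,q^\pm).$$

Let $u$ equal $\theta^+$ on $S$ and $\theta^-$ on $S^c$. Both $u$ and $\hat Q$ are functions of $\xi$. By Proposition 6.2, $\mathrm{Ent}(\xi)\le CV\log N$. By (3.3), a negligible variable selected by $\xi$ therefore has expectation at most $o(1)V$.

Step 1. We change the parameter from $\theta$ to $u$. By (3.4) and Jensen's inequality on $\Omega_\xi$,

$$|T|f_T(\theta)+\frac1N\mathbb E[H_u(x)-H_\theta(x)]\le\mathbb EF(u;\Omega_\xi)+o(1)V.$$

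Let $Y$ be the observation at $\theta$. By the Nishimori identity, $W'_v=Y_v-\sqrt{2t/N^{p-1}}\,\tilde x_v$ is standard Gaussian and independent of $x$. Substitute $W_v=W_v'+\sqrt{2t/N^{p-1}}\,(\tilde x_v-\tilde X_v)$ in the Hamiltonians. The contribution of $v$ to $(H_u-H_\theta)(x)/N$ becomes

$$(t_v-t)\,\mathsf H(R_v(x,X))+O(w^2)+O(w)\,N^{-\frac{p+1}2}|\tilde x_v\cdot W'_v|.$$

The last term has expectation $O(wN^{-1/2})$.

Next, consider a fixed block $\square$. By (4.6) and (6.1), $\min_\sigma\max_{v\in\square^*}\mathsf{dev}(Q_v,q^\sigma)$ tends to $0$ in probability. When this quantity is small, the minimizing sign is the type of $\square$. It equals $\sigma(v)$ for $v\in\square$, unless the block was flipped. Using also (4.6) and Lemma 4.1, we get

$$\sum_v\mathbb E\big|\mathsf H(R_v(x,X))-e^{\sigma(v)}\big|\le(o(1)+Cm_\ell)|T|.$$

Since $t_v-t=\sigma(v)w/2$, it follows that

$$|T|\Big(f_T(\theta)+\frac w2\big(\rho e^+-(1-\rho)e^-\big)-w\big(o(1)+Cm_\ell\big)\Big)\le\mathbb EF(u;\Omega_\xi)+o(1)V.\tag{7.4}$$

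Step 2. We cut along $\Gamma$. Proposition 4.2(2) and (5.1) give

$$\begin{aligned}\mathbb EF(u;\Omega_\xi)\le{}&\mathbb E\big[F^{T,\hat Q}(u)+G_{\pi^+}(U^+)+G_{\pi^-}(U^-)\big]\\&+2t_cC_1\,\mathbb E\sum_{v\in\Gamma}\mathsf{dev}(Q_v,\hat Q_v)+o(1)V.\end{aligned}\tag{7.5}$$

Consider $F^{T,\hat Q}(u)$ for a fixed, nonrandom value of $\xi$. It is a sum over $z\in T$ of independent terms, each subgaussian with proxy $C/N$. For $z\notin\Gamma$, the term has mean $\Psi_{\theta^{\sigma(z)}}(q^{\sigma(z)})$. For $z\in\Gamma$, its mean is $\Psi_{\theta^{\sigma(z)}}(q^{\sigma(z)})-\mathcal E_z(\hat Q)+o(1)$, because $\theta^\pm\to\theta_c$.

Let $\varphi_z^\pm$ be the centered term at $z$ in $F^{T,q^\pm}(\theta^\pm)$. The centered version of $F^{T,\hat Q}(u)$ equals

$$\sum_{z\in S}\varphi^+_z+\sum_{z\notin S}\varphi_z^-$$

plus a negligible sum over $\Gamma$. After multiplication by $c\sqrt N$, the displayed sum satisfies the hypothesis of Proposition 6.2 as a process indexed by $S$. Returning to the random $\xi$, we conclude that

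$$\mathbb EF^{T,\hat Q}(u)\le|T|\big(\rho\Psi_{\theta^+}(q^+)+(1-\rho)\Psi_{\theta^-}(q^-)\big)-\mathbb E\sum_{z\in\Gamma}\mathcal E_z(\hat Q)+o(1)V.\tag{7.6}$$

Step 3. We bound $\mathbb EG_{\pi^+}(U^+)$. Proposition 5.1 does not apply directly, because $U^+$ depends on the disorder. Let $\omega'$ be a copy of $\omega$, independent of $(\omega,x)$. For $U\subset T$, let $\omega^U$ equal $\omega$ on $U$ and $\omega'$ elsewhere. By the locality of $G$ and (5.1),

$$G_{\pi^+}(U^+;\omega)+G_{\pi^+}(U^-;\omega')=G_{\pi^+}(T;\omega^S)+\big[F^{\Gamma,q^+}(\theta^+)-F(\theta^+)\big](\omega^S).$$

We estimate the three terms other than the first.

- For a fixed splitting, $\omega^S$ has the law of $\omega$. By Proposition 4.2(1), the last term is negligible, so its expectation is at most $o(1)V$.
- For fixed $U$ and $U'$, the fields $\omega^U$ and $\omega^{U'}$ agree outside $U\triangle U'$ and are independent copies on it. By Lemma 3.1(1), Proposition 6.2 applies to $c\sqrt N\,G_{\pi^+}(T;\omega^U)$. Hence $\mathbb EG_{\pi^+}(T;\omega^S)\le g_{\pi^+}|T|+o(1)V$.
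- The field $\omega'$ is independent of the splitting. Proposition 5.1 therefore gives $\mathbb EG_{\pi^+}(U^-;\omega')\ge g_{\pi^+}\mathbb E|U^-|-\frac\tau8\mathbb E|\Gamma|$.

Since $|T|-|U^-|=|S|+|\Gamma\setminus S|$ and $|g_{\pi^+}|\le\tau/8$, we obtain

$$\mathbb EG_{\pi^+}(U^+)\le\rho\,g_{\pi^+}|T|+\frac\tau4\mathbb E|\Gamma|+o(1)V.\tag{7.7}$$

Exchanging $S$ and $S^c$ gives the same bound for $\mathbb EG_{\pi^-}(U^-)$, with $(1-\rho)g_{\pi^-}$ in place of $\rho\,g_{\pi^+}$.

Step 4. Insert (7.6), (7.7) and its counterpart into (7.5). Using (6.3) and $\Psi_{\theta^\pm}(q^\pm)+g_{\pi^\pm}=f_T(\theta^\pm)$, we get

$$\mathbb EF(u;\Omega_\xi)\le|T|\big(\rho f_T(\theta^+)+(1-\rho)f_T(\theta^-)\big)-\frac\tau2\mathbb E|\Gamma|+o(1)V.$$

Combine this with (7.4), divide by $|T|$, and bound $o(1)P_\ell$ by $\tau P_\ell/4$. ∎

## 8. Continuity in dimensions one and two

We prove Theorem 2.2 using the mechanism of [2]. A shift of the noise that is hard to detect would move the difference of two free energies by more than its boundary allows. Here $N$ is fixed, and constants may depend on it.

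Let $\Lambda=\{1,\dots,m\}^d$. Let $\mathcal Z^{\rm f}$ be the partition function of the sites in $\Lambda+B$, with their side channels and the observations $(Y_v)_{v\in\Lambda}$. Let $\mathcal Z^{\rm w}$ be the same with $x_z$ frozen to $X_z$ on the outer layer of $\Lambda+B$. The two Hamiltonians differ in $O(m^{d-1})$ terms, so

$$\mathbb E|\log\mathcal Z^{\rm w}-\log\mathcal Z^{\rm f}|\le Cm^{d-1}.\tag{8.1}$$

By forward and backward martingale convergence, $\langle\tilde x_v\rangle^{\rm f}$ and $\langle\tilde x_v\rangle^{\rm w}$ converge in $L^2$ as $\mathrm{dist}(v,\Lambda^c)\to\infty$. The limits are translation-covariant functions of the i.i.d. field $\omega$. The ergodic theorem then gives, in every dimension,

$$\frac1{m^dN^p}\sum_{v\in\Lambda}\tilde X_v\cdot\big(\langle\tilde x_v\rangle^{\rm w}-\langle\tilde x_v\rangle^{\rm f}\big)\longrightarrow e_N^{\rm w}(t)-e_N(t)\quad\text{in }L^1.\tag{8.2}$$

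*Proof of Theorem 2.2.* Let $t>0$. Let $\phi(\lambda)$ be the value of $\log\mathcal Z^{\rm w}-\log\mathcal Z^{\rm f}$ after replacing $W_v$ by $W_v+\lambda\tilde X_v/m$ for $v\in\Lambda$. The bound (8.1) holds for $\phi(\lambda)$, uniformly in $\lambda\in[0,m]$. Moreover, $m^{1-d}\phi'(\lambda)$ equals $\sqrt{2tN^{p+1}}$ times the left side of (8.2), evaluated at the shifted disorder.

The shifted disorder has a density with respect to the original one, and this density has second moment at most $\exp(C\lambda^2m^{d-2})$. For $d\le2$, this is bounded in $m$. Hence, for each fixed $\lambda$, the convergence (8.2) also holds in probability for the shifted disorder. The left side of (8.2) is bounded, so dominated convergence gives

$$\lambda\sqrt{2tN^{p+1}}\,\big(e_N^{\rm w}(t)-e_N(t)\big)=\lim_{m\to\infty}m^{1-d}\,\mathbb E[\phi(\lambda)-\phi(0)]\le2C.$$

Letting $\lambda\to\infty$ shows that $e^{\rm w}_N(t)=e_N(t)$. At $t=0$, this equality holds because the sites are independent. Continuity now follows from Lemma A.1. ∎

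## Appendix A. The infinite-volume limit

**Lemma A.1.** *In every dimension, $e_N$ is nondecreasing and left-continuous, and $e_N^{\rm w}(t)=e_N(t+)$. Moreover,*

$$e_N(t)\le\liminf_{n\to\infty}\partial_tf_T(t,h)\le\limsup_{n\to\infty}\partial_tf_T(t,h)\le e_N(t+).$$

*In particular, $f_T(t,h)\to\psi(h)+\int_0^te_N$ as $n\to\infty$.*

*Proof.* Define $e_{N,m}$ like $e_N$, using only the observations indexed by $\{|z|\le m\}$. Both $e_{N,m}$ and $e^{\rm w}_{N,m}$ are computed from a posterior on finitely many sites, so they are continuous and nondecreasing in $t$. As $m\to\infty$, we have $e_{N,m}\uparrow e_N$ and $e^{\rm w}_{N,m}\downarrow e_N^{\rm w}$. Hence $e_N$ is left-continuous and $e_N^{\rm w}$ is right-continuous.

By (3.1), the expectation of the left side of (8.2) is the derivative in $t$ of

$$\frac1{Nm^d}\,\mathbb E[\log\mathcal Z^{\rm w}-\log\mathcal Z^{\rm f}].$$

Integrating in $t$ and using (8.1) shows that $e_N^{\rm w}=e_N$ almost everywhere. Therefore $e_N^{\rm w}(t)=e_N(t+)$ for every $t$.

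Finally, discarding observations can only decrease the first quantity in (3.1), and revealing part of the signal can only increase it. Thus $e_{N,m}\le\partial_tf_T\le e^{\rm w}_{N,m}$ when $n$ is large in terms of $m$. Letting $n\to\infty$ and then $m\to\infty$ completes the proof. ∎
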